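\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathrsfs,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{hyp}[thm]{Hypothesis}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand\NN{\mathbb{N}}
\newcommand\RR{\mathbb{R}}
\newcommand\TT{\mathbb{T}}
\newcommand\sD{\mathscr{D}}
\newcommand\sG{\mathscr{G}}
\newcommand\sO{\mathscr{O}}
\newcommand\sP{\mathscr{P}}
\newcommand\sS{\mathscr{S}}
\newcommand\sU{\mathscr{U}}
\newcommand\sX{\mathscr{X}}
\newcommand\sfa{\mathsf{a}}
\newcommand\sfb{\mathsf{b}}
\newcommand\sfs{\mathsf{s}}
\newcommand\sfM{\mathsf{M}}
\newcommand\bw{\mathbf{w}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

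\begin{document}

\title[Free boundary problems without ellipticity or non-degeneracy]
{Smooth solutions to degenerate-parabolic free boundary problems without ellipticity or non-degeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider a fully nonlinear equation $p_t=F(x,p,Dp,D^2p)$, imposed on the unknown set $\{p>0\}$. If $F$ is smooth and obeys the monotonicity conditions that underlie the comparison principle, we prove that every smooth initial function gives rise, for a short time, to a unique solution which is $C^\infty$ up to the free boundary. This removes both structural assumptions from the theorem of Daskalopoulos and Hamilton on the porous medium equation. The diffusion may degenerate in any set of directions, and the gradient of the initial pressure may vanish on the free boundary, which may be arbitrarily singular. The proof rests on a tame estimate for linear operators with non-negative characteristic form on a manifold with boundary. No boundary condition is imposed, and the drift is only required not to point outward. The same estimate gives regularity up to the boundary for $-\vartheta\tr(aD^2)-b\cdot D+c$ on $\{\vartheta>0\}$, where $\vartheta$ is an arbitrary smooth function.
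\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sec:Introduction}
This article concerns smoothness up to the free boundary for equations of porous medium type, and the boundary-degenerate linear operators which govern it. If $u_t=\Delta u^m$ with $m>1$, then the pressure, $p=\frac{m}{m-1}u^{m-1}$, obeys
\begin{equation}
\label{eq:Pressure}
p_t=(m-1)p\Delta p+|Dp|^2\quad\hbox{on }\{p>0\}.
\end{equation}
P. Daskalopoulos and R. Hamilton \cite{DH} and H. Koch \cite{Koch} proved that the pressure is smooth up to the free boundary for a short time if its initial gradient does not vanish there. Their work uses two kinds of non-degeneracy. The diffusion acts in all directions, and its coefficient vanishes to exactly first order along a smooth hypersurface. The same two assumptions enter the Schauder theory of P. M. N. Feehan and C. A. Pop \cite{FP} for
\begin{equation}
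\label{eq:A}
Av:=-\vartheta\tr(aD^2v)-b\cdot Dv+cv,
\end{equation}
in which $\vartheta=x_d$, the matrix $a$ is positive definite, and $b$ points strictly inward. They proposed the study of general functions $\vartheta$ in \cite[\S 1.3]{FP}.

We show that smoothness of solutions depends on neither assumption. Let $\TT:=\RR/2\pi\mathbb{Z}$ and let $\sS(d)$ be the space of symmetric $d\times d$ matrices. We study
\begin{equation}
\label{eq:FBP}
p_t=F(x,p,Dp,D^2p)\quad\hbox{on }\{p>0\},\qquad p(0,\cdot)=p_0 .
\end{equation}
A \emph{smooth solution} is a function $p\in C^\infty([0,T]\times\TT^d)$ which obeys \eqref{eq:FBP}. The quantity of interest is its positive part, $p_+$. As for \eqref{eq:Pressure}, there is no separate free boundary condition: the equation itself moves the front with normal speed $F/|Dp|$. We use the torus for convenience; problems with bounded support in $\RR^d$ reduce to this case.

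\begin{hyp}[Monotonicity]
\label{hyp:F}
The function $F=F(x,z,q,M)$ is smooth on $\TT^d\times\RR\times\RR^d\times\sS(d)$, obeys $F(x,0,0,0)=0$, and
\begin{align}
\label{eq:H1}
F_M&\geq 0\quad\hbox{when }z\geq 0,\\
\label{eq:H2}
F_Mq&=0\quad\hbox{when }z=0,\\
\label{eq:H3}
q\cdot F_q+\tr(F_MM)&\geq F\quad\hbox{when }z=0.
\end{align}
\end{hyp}

Condition \eqref{eq:H1} is the usual requirement for comparison at an interior point. Condition \eqref{eq:H2} says that, for $q\neq0$, the value $F(x,0,q,M)$ depends only on the restriction of the quadratic form $M$ to $q^\perp$. Condition \eqref{eq:H3} says that $\lambda^{-1}F(x,0,\lambda q,\lambda M)$ is non-decreasing in $\lambda>0$. Given \eqref{eq:H1}, these two conditions are therefore equivalent to
\begin{equation}
\label{eq:Monotone}
F(x,0,\lambda q,M')\geq\lambda F(x,0,q,M)
\quad\hbox{if } q\neq0,\ \lambda\geq1,\hbox{ and } M'\geq\lambda M\hbox{ on }q^\perp .
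\end{equation}
In words, when one profile touches another from above at a point of the front, the upper front moves at least as fast.

\subsection{Summary of main results}
\label{subsec:Summary}
Our principal result is that monotonicity alone implies local well-posedness in $C^\infty$.

\begin{thm}[Existence and uniqueness of a solution which is smooth up to the free boundary]
\label{thm:Main}
Assume Hypothesis \ref{hyp:F}. For every $p_0\in C^\infty(\TT^d)$, there are $T>0$ and a smooth solution, $p$, to \eqref{eq:FBP} on $[0,T]$. Moreover:
\begin{enumerate}
\item\label{item:Unique} If $\tilde p$ is another smooth solution and $\tilde p_+=p_+$ at $t=0$, then $\tilde p_+=p_+$ for as long as both exist.
\item\label{item:Flow} There is a smooth family of diffeomorphisms, $\Phi_t$, of $\TT^d$ such that $\{p(t,\cdot)>0\}=\Phi_t(\{p_0>0\})$.
\item\label{item:Parameters} If $p_0$ and $F$ depend smoothly on a parameter in $\TT^k$, then $T$ can be chosen independently of the parameter, and $p$ can be chosen to depend smoothly on it.
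\end{enumerate}
\end{thm}

\begin{rmk}[Role of the hypotheses]
None of \eqref{eq:H1}--\eqref{eq:H3} can be omitted. Without \eqref{eq:H1}, the equation may be backward parabolic. The equation $p_t=\Delta p$ violates only \eqref{eq:H2}, and $p_t=-|Dp|^2$ violates only \eqref{eq:H3}. In both cases one may solve the equation on all of $\TT^d$, and changing $p_0$ on $\{p_0<0\}$ changes $p_+$ at once, so uniqueness fails. The restriction to short times is needed even for \eqref{eq:Pressure}, because waiting times end and holes close \cite{ACK,AG}.
\end{rmk}

\begin{cor}[Porous medium equations with an arbitrary non-negative permeability]
\label{cor:PME}
Let $m>1$, let $a:\RR^d\to\sS(d)$ and $b:\RR^d\to\RR^d$ be smooth, and assume $a\geq0$. Let $p_0\in C^\infty(\RR^d)$ be such that $\{p_0>0\}$ is bounded. Then there are $T>0$ and $p\in C^\infty([0,T]\times\RR^d)$, with $p_+(0,\cdot)=(p_0)_+$, such that $u=\left(\frac{m-1}{m}p_+\right)^{1/(m-1)}$ is a distributional solution to
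\begin{equation}
\label{eq:GeneralPME}
u_t+\Div(bu)=\Div(aDu^m)\quad\hbox{on }(0,T)\times\RR^d.
\end{equation}
If $Dp_0\neq0$ on $\partial\{p_0>0\}$, then the free boundary is a $C^\infty$ hypersurface in space and time.
\end{cor}

Equation \eqref{eq:GeneralPME} includes the kinetic equation $u_t+v\cdot D_xu=\Delta_vu^m$ and the porous medium equation on a Carnot group. The front may have characteristic points, where $aDp=0$. For the kinetic equation, every compact smooth front has such points. Corollary \ref{cor:PME} shows that they cause no loss of smoothness, and it requires no bracket condition. Theorem \ref{thm:Main} also applies to equations whose ellipticity degenerates with the gradient. Examples are the pressure equations for the infinity Laplacian and for the orthotropic $r$-Laplacian with $r\geq4$ even,
\[
p_t=p\langle D^2p\,Dp,Dp\rangle+\tfrac12|Dp|^4,
\qquad
p_t=\sum_{i=1}^d\left((r-2)\,p\,p_{x_i}^{r-2}p_{x_ix_i}+p_{x_i}^r\right).
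\]

We next state the linear theorem behind these results. Let $P:=[0,1]\times\TT^d$, with coordinates $(z,x)$, and let $\rho:=z(1-z)$.

\begin{defn}[Admissible operator]
\label{defn:Admissible}
An operator
\begin{equation}
\label{eq:L}
Lu=\rho\alpha u_{zz}+2\rho\beta\cdot D_xu_z+\tr(\gamma D_x^2u)+b^0u_z+\sum_{i=1}^db^iu_{x_i}+cu,
\end{equation}
whose \emph{coefficients} $\alpha,\beta^i,\gamma^{ij},b^i,c$ belong to $C^\infty(P)$, is \emph{admissible} if
\[
\sfa:=\begin{pmatrix}\alpha&\sqrt\rho\,\beta^T\\ \sqrt\rho\,\beta&\gamma\end{pmatrix}\geq0\quad\hbox{on }P
\qquad\hbox{and}\qquad
\rho'b^0\geq0\quad\hbox{on }\partial P.
\]
\end{defn}

Thus the principal symbol is non-negative on $P$ and vanishes in the conormal direction, and the drift does not point outward. These are precisely the conditions under which $Lu\leq cu$ at every maximum point in $P$ of every smooth function $u$. We write $|\cdot|_r$ and $\|\cdot\|_r$ for the $C^r$ and Zygmund norms in the variables $(\theta,x)$, where $z=\sin^2(\theta/2)$; see Section \ref{sec:Preliminaries}. We let $|L|_r$ denote the sum of the norms $|\cdot|_r$ of the coefficients of $L$.

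\begin{thm}[Smooth solvability and tame estimate for admissible operators]
\label{thm:Linear}
Let $L$ be admissible, with $|L|_4\leq B$. For each $f\in C^\infty(P)$, there is a unique solution, $u=:e^{tL}f\in C^\infty([0,\infty)\times P)$, to $u_t=Lu$ with $u(0,\cdot)=f$. For each integer $r\geq3$, there is a constant, $C=C(B,d,r)$, such that
\begin{equation}
\label{eq:Tame}
\|e^{tL}f\|_r\leq C\left(\|f\|_r+|L|_{r+1}\|f\|_3\right),\quad 0\leq t\leq1.
\end{equation}
\end{thm}

Finally, we return to \eqref{eq:A}. Let $\sO:=\{\vartheta>0\}\subset\TT^d$, and note that every open set has this form for some smooth $\vartheta$. We let $C^k(\bar\sO)$ denote the space of restrictions to $\bar\sO$ of functions in $C^k(\TT^d)$, with the quotient norm.

\begin{thm}[Regularity up to the boundary for an arbitrary smooth degeneracy factor]
\label{thm:Theta}
Let $\vartheta,a,b,c$ be smooth on $\TT^d$, with $a\geq0$. Suppose there are $g_0,g_1\in C^\infty(\TT^d)$ such that
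\begin{equation}
\label{eq:Inward}
b\cdot D\vartheta=g_0+g_1\vartheta\quad\hbox{on }\sO,\qquad g_0\geq0\quad\hbox{on }\TT^d.
\end{equation}
For each integer $k\geq2$, there are constants $\mu_k$ and $C$ such that the following holds. If $\mu\geq\mu_k$ and $f\in C^\infty(\TT^d)$, then $(A+\mu)u=f$ on $\sO$ has a unique solution $u\in C^k(\bar\sO)$, and
\[
\|u\|_{C^k(\bar\sO)}\leq C\|f\|_{C^{2k+1}(\TT^d)}.
\]
Moreover, the problem $u_t+Au=0$ on $(0,\infty)\times\sO$, $u(0,\cdot)=f$, has a unique solution which is the restriction of a function in $C^\infty([0,\infty)\times\TT^d)$.
\end{thm}

\begin{rmk}[The conditions on $b$ and $\mu$]
If $D\vartheta\neq0$ on $\partial\sO$, then \eqref{eq:Inward} just means that $b\cdot D\vartheta\geq0$ on $\partial\sO$. For any $\vartheta$, it holds when $b=a'D\vartheta+\vartheta b'$ with $a',b'$ smooth and $a'\geq0$. It also allows a non-zero drift at singular points, for example $b=\partial_{x_1}$ near the cusp defined by $\vartheta=x_1^3-x_2^2$. The dependence of $\mu_k$ on $k$ reflects the solutions $x^\lambda$ to $-x^2u''+\mu u=0$, where $\lambda(\lambda-1)=\mu$.
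\end{rmk}

\subsection{Connections with earlier research}
\label{subsec:Survey}
The method of \cite{DH} was extended to the $p$-Laplacian evolution \cite{DHp}, the Gauss curvature flow with flat sides \cite{DHGauss}, and generalized porous medium equations \cite{DR}. In these works the linearized operator is inverted with a maximal gain of regularity, and this is where both kinds of non-degeneracy are used.

The closest predecessor of our article is the work of A. Chau and B. Weinkove \cite{CW}. They combine a linear theory under Fichera's condition with the Nash--Moser theorem, and obtain a new proof of smooth existence for \eqref{eq:Pressure} when $1<m\leq2$ and the initial pressure is non-degenerate. We use the same overall strategy, with a different linear theorem.

In the absence of a boundary, propagation of smoothness for operators with non-negative characteristic form is due to O. A. Ole\u{\i}nik; see \cite{OR} and \cite[\S 3.2]{SV}. That theorem does not apply to \eqref{eq:L}, because the principal symbol usually has no non-negative extension across $\partial P$. The energy methods of G. Fichera \cite{Fichera} and of J. J. Kohn and L. Nirenberg \cite{KN} dispense with a boundary condition when $\rho'b^0\geq\alpha$ on $\partial P$. For the linearization of \eqref{eq:Pressure}, this means $m\leq2$. See also \cite{BK} for parabolic equations whose symbol vanishes in the conormal direction.

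In the range $0\leq\rho'b^0<\alpha$, the results known to us require either special coefficients, as in \cite{CC,Ethier}, or ellipticity in a weighted sense, as in \cite{DH,EM,FP,Pop}. From this literature we use only the qualitative existence theorem of C. L. Epstein and R. Mazzeo \cite{EM}, and we apply it only to regularized operators.

Several other ingredients are classical. Smoothing the coefficients and adding ellipticity at a scale that depends on the frequency are familiar from paradifferential calculus \cite{Bony} and weakly hyperbolic equations \cite{CJS}. Our correction of a dyadic parametrix by a Volterra series follows the pattern of \cite{Smith}. The hodograph transformation is used in \cite{DH,Koch}, and our way of applying the Nash--Moser theorem comes from \cite{HamiltonRicci}.

\subsection{Extensions and open questions}
We work with $C^\infty$ data throughout and do not determine the least regularity for which Theorem \ref{thm:Main} holds. It would also be interesting to find a sharp continuation criterion, and to decide whether \eqref{eq:Inward} may be replaced by invariance of $\bar\sO$ under the forward flow of $b$. We do not treat degeneracy factors which are merely H\"older continuous, which are also mentioned in \cite[\S 1.3]{FP}.

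\subsection{Outline and main ideas of the article}
Section \ref{sec:Preliminaries} contains definitions and the results that we quote. Section \ref{sec:Frequency} is the heart of the article. There we show that data of frequency $\Lambda$ remain at frequency $\Lambda$ when the coefficients are smoothed at scale $1/\Lambda$ and a viscosity $\Lambda^{-2}$ is added. We use Bernstein's method, applied to a weighted sum of squares of derivatives. When $\rho'b^0$ is small compared with $\alpha$, the terms with one or two normal derivatives produce errors which we can control only by derivatives of higher order. We therefore sum over derivatives of \emph{all} orders, with weights that are Gaussian in the total order and logarithmically convex in the first few normal derivatives.

In Section \ref{sec:Linear}, we sum over frequencies and prove Theorems \ref{thm:Linear} and \ref{thm:Theta}. In Section \ref{sec:Nonlinear}, we prove Theorem \ref{thm:Main} and Corollary \ref{cor:PME}. Both applications rest on one observation: when ellipticity is not needed, a singular boundary can be made flat by adding a variable. We evolve all of the functions $p_0+s$ together and use their value, $z$, as a coordinate. The resulting equation has no diffusion across the graphs of these functions, but its domain is $\{z\geq0\}$, whatever the zero set of $p_0$ may be. Appendix \ref{sec:Comparison} contains the comparison principle.

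\subsection{Notation and conventions}
We write $\NN=\{0,1,2,\ldots\}$. On $P$, the index $0$ refers to $z$, and $e_0,\ldots,e_d$ is the standard basis of $\RR^{1+d}$. For $\kappa=(k,l)\in\NN\times\NN^d$, we set $D^\kappa=\partial_z^kD_x^l$ and $|\kappa|=k+|l|$. For other multi-indices, $\mu$ and $\nu$, the number of $z$-derivatives is denoted by $\mu_0$ and $\nu_0$. Constants $C$ may change from line to line.

\section{Preliminaries}
\label{sec:Preliminaries}
By Whitney's theorem \cite{Whitney}, the substitution $z=\sin^2(\theta/2)$ identifies $C^\infty(P)$ with the space of smooth functions of $(\theta,x)\in\TT^{1+d}$ which are even in $\theta$. For $0\leq\theta\leq\pi$, we have
\[
\sqrt\rho=\tfrac12\sin\theta,\qquad (\rho')^2=1-4\rho,\qquad
\partial_\theta=\sqrt\rho\,\partial_z,\qquad
\partial_\theta^2=\rho\,\partial_z^2+\tfrac12\rho'\partial_z .
\]
We let $|u|_r$ be the $C^r(\TT^{1+d})$ norm of $u$ in these variables. Since $u_\theta$ vanishes at the zeros of $\sin\theta$,
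\begin{equation}
\label{eq:Loss}
|u_z|_r+|\rho u_{zz}|_r+|\rho D_xu_z|_r\leq C|u|_{r+2}.
\end{equation}

Fix a radial function $\varphi\in C^\infty(\RR^{1+d})$ which is supported in the unit ball and equals one near the origin. Let $S_\Lambda$ be the Fourier multiplier on $\TT^{1+d}$ with symbol $\varphi(\cdot/\Lambda)$. In the variables $(\theta,x)$, set $\Delta_0:=S_1$ and $\Delta_j:=S_{2^j}-S_{2^{j-1}}$ for $j\geq1$. These operators preserve evenness. For integers $r\geq1$, we define
\[
\|u\|_r:=\sup_{j\geq0}2^{jr}|\Delta_ju|_0,\qquad\hbox{so that}\qquad C^{-1}|u|_{r-1}\leq\|u\|_r\leq C|u|_r .
\]

\begin{lem}[Weak maximum principle]
\label{lem:MP}
Let $L=L(t)$ be admissible for each $t\in[0,T]$, with $c=0$. If $W\in C^\infty([0,T]\times P)$ obeys $(\partial_t-L)W\leq CW+R$ for constants $C,R\geq0$, then $W\leq e^{Ct}(\sup W_+(0,\cdot)+Rt)$.
\end{lem}

\begin{proof}
Suppose that a smooth function $v$ attains its maximum over $P$ on $\partial P$. At that point $\rho=0$, $D_xv=0$, $D_x^2v\leq0$, and $b^0v_z\leq0$, so $Lv\leq0$. The same inequality holds at an interior maximum. Hence, for $\eps>0$, the function $e^{-Ct}W-(R+\eps)t$ can attain its maximum only at $t=0$.
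\end{proof}

We shall use the following two known results. The first is due to Freidlin and to Phillips and Sarason; see \cite[Theorem 5.2.3]{SV}.

\begin{lem}[Lipschitz square root]
\label{lem:Root}
If $h:\RR\to\sS(n)$ is $C^2$, with $h\geq0$ and $|h''|\leq B$, then $h^{1/2}$ is Lipschitz, with a constant depending only on $B$ and $n$.
\end{lem}

The second is the existence theorem for generalized Kimura operators \cite[Theorem 10.0.2]{EM}; see also \cite[Theorem 1.4]{Pop}.

\begin{thm}[Solvability in the elliptic case]
\label{thm:EM}
Let $L$ be admissible, with $c=0$ and $\sfa$ positive definite on $P$. Let $k\in\NN$ and $\delta\in(0,1)$. Then $u\mapsto((\partial_t-L)u,\,u(0,\cdot))$ is an isomorphism
\[
C^{k,2+\delta}_{WF}([0,1]\times P)\to C^{k,\delta}_{WF}([0,1]\times P)\times C^{k,2+\delta}_{WF}(P).
\]
In particular, smooth data give a solution in $C^\infty([0,1]\times P)$.
\end{thm}

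These are H\"older spaces for the distance defined by $(\theta,x)$, and we need only two of their properties. The $C^{k,2+\delta}_{WF}$ norm of $u$ controls $\sup|D^\kappa u|$ for $|\kappa|\leq k$. Any operator of the form \eqref{eq:L}, admissible or not, maps $C^{k,2+\delta}_{WF}$ to $C^{k,\delta}_{WF}$, with norm at most a constant times the $C^{k+1}(P)$ norm of its coefficients.

\section{A priori estimates at a single frequency}
\label{sec:Frequency}
Throughout this section, we assume the

\begin{hyp}[Operator regularized at frequency $\Lambda$]
\label{hyp:Lambda}
The operator $L$ is admissible, with $c=0$. There are constants $B,\Lambda\geq1$ such that each coefficient, $\phi$, of $L$ obeys
\begin{equation}
\label{eq:Coefficients}
|D^\nu\phi|\leq B\Lambda^{(|\nu|-2)_+},\quad\forall\,\nu\in\NN^{1+d},
\end{equation}
and such that
\begin{equation}
\label{eq:Viscosity}
\sfa\geq\Lambda^{-2}I\quad\hbox{on }P,\qquad\rho'b^0\geq\Lambda^{-2}\quad\hbox{on }\partial P.
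\end{equation}
\end{hyp}

Unless we say otherwise, constants in this section depend only on $B$ and $d$. Our goal is the

\begin{prop}[Propagation of frequency]
\label{prop:Frequency}
Assume Hypothesis \ref{hyp:Lambda}. Let $f\in C^\infty(P)$ be a trigonometric polynomial of degree at most $\Lambda$ in each of the variables $\theta,x_1,\ldots,x_d$. Let $u=e^{tL}f$ be the solution given by Theorem \ref{thm:EM}. Then
\[
|u(t)|_r\leq C(B,d,r)\,\Lambda^r|f|_0,\quad\forall\,r\in\NN,\quad 0\leq t\leq1.
\]
\end{prop}

\subsection{Weighted derivatives and their dissipation}
The function $\rho'b^0$ is Lipschitz in $z$. By \eqref{eq:Viscosity}, we can therefore fix $C_0=C_0(B)$ such that
\[
\sfb:=\rho'b^0+C_0\rho\geq\Lambda^{-2}+\rho\quad\hbox{on }P.
\]
We extend $\sfa$ to all $\theta\in\TT$ by writing $\frac12\sin\theta$ in place of $\sqrt\rho$. The matrix $\sfa(-\theta,x)$ is conjugate to $\sfa(\theta,x)$ by a reflection, so the extension is positive definite. Its second derivatives in $(\theta,x)$ are bounded by $C$. Set $\sfs:=\sfa^{1/2}$. Lemma \ref{lem:Root} gives
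\begin{equation}
\label{eq:Glaeser}
|\partial_\theta\sfs|+|D_x\sfs|\leq C,\qquad|D_x\alpha|\leq C\sqrt\alpha,\qquad|D_xb^0|\leq C\sqrt\sfb .
\end{equation}
For the last inequality, we used $|D_xb^0|^2=|D_x\sfb|^2+4\rho|D_xb^0|^2$. On $\partial P$, the matrix $\sfa$ is block diagonal, so $\sfs e_0=\sqrt\alpha\,e_0$ there. Both sides of this identity are Lipschitz in $\theta$, and hence
\begin{equation}
\label{eq:Block}
|\sfs e_0-\sqrt\alpha\,e_0|\leq C\sqrt\rho\quad\hbox{on }P.
\end{equation}

For $\kappa=(k,l)$ and $0<z<1$, we define
\begin{gather*}
v_\kappa:=D^\kappa u,\qquad w_\kappa:=\Lambda^{-|\kappa|}\rho^{k/2}v_\kappa,\qquad
\bw_\kappa:=(w_{\kappa+e_0},\ldots,w_{\kappa+e_d}),\\
g_\kappa:=\Lambda|\sfs\bw_\kappa|,\qquad
\eta_\kappa:=\sqrt{\sfb/\rho}\,|w_\kappa|,\qquad
\zeta_\kappa:=\sqrt{\alpha/\rho}\,|w_\kappa|.
\end{gather*}
The dissipation that will be available to us is
\[
h_\kappa:=\left(g_\kappa^2+1_{\{k\geq1\}}\eta_\kappa^2+1_{\{k\geq2\}}\zeta_\kappa^2\right)^{1/2},
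\qquad H_n:=\max_{|\mu|\leq n}h_\mu .
\]
By \eqref{eq:Viscosity} and the lower bound for $\sfb$,
\begin{equation}
\label{eq:ViscousBounds}
|\bw_\kappa|\leq g_\kappa\qquad\hbox{and}\qquad\Lambda^{-1}\rho^{-1/2}|w_\kappa|\leq\eta_\kappa .
\end{equation}
In particular, $|w_\kappa|\leq H_{|\kappa|-1}$ when $\kappa\neq0$.

Let $Y:=\alpha\partial_z+\beta\cdot D_x$, and define
\begin{align*}
Q_\kappa&:=-\Lambda^{-|\kappa|}\rho^{k/2}\left((L-\partial_t)v_\kappa+k\rho'Yv_\kappa\right),\\
J_\kappa&:=\Lambda^{-2|\kappa|}\rho^kv_\kappa Yv_\kappa=\Lambda\rho^{-1/2}w_\kappa\langle\sfs e_0,\sfs\bw_\kappa\rangle .
\end{align*}
Let $\Gamma$ denote the principal symbol of $L$, viewed as a bilinear form. Then
\begin{gather*}
\Lambda^{-2|\kappa|}\rho^k\Gamma(Dv_\kappa,Dv_\kappa)=g_\kappa^2,\qquad
\Gamma(D\rho^k,Dv_\kappa)=k\rho^k\rho'Yv_\kappa,\\
L\rho^k=\left(k(k-1)\alpha(\rho')^2+k\rho'b^0\right)\rho^{k-1}-2k\alpha\rho^k .
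\end{gather*}
The product rule, applied to $\rho^kv_\kappa^2$, therefore gives
\begin{equation}
\label{eq:Identity}
\begin{aligned}
(L-\partial_t)w_\kappa^2&=2g_\kappa^2+k\eta_\kappa^2+k(k-1)\zeta_\kappa^2+2k\rho'J_\kappa-2w_\kappa Q_\kappa\\
&\quad-\left(4k(k-1)\alpha+2k\alpha+kC_0\right)w_\kappa^2 .
\end{aligned}
\end{equation}

\subsection{Estimates for the commutator and the cross term}
We have $Q_0=0$, and we now bound the remaining commutators.

\begin{lem}[Commutator estimate]
\label{lem:Commutator}
If $|\kappa|=n\geq1$, then $|Q_\kappa|\leq C^nH_n$.
\end{lem}

\begin{proof}
Differentiating $u_t=Lu$ yields
\[
-(L-\partial_t)v_\kappa=\sum_{0<\nu\leq\kappa}\binom{\kappa}{\nu}L^{(\nu)}v_{\kappa-\nu},
\]
where $L^{(\nu)}$ is obtained from $L$ by applying $D^\nu$ to $\rho\alpha$, $\rho\beta$, $\gamma$, and the $b^i$. The binomial coefficients sum to at most $2^n$, and the one for $\nu=e_0$ equals $k$. We subtract $\rho'Yv_\kappa$ from $L^{(e_0)}v_{\kappa-e_0}$. It is then enough to show that each term, after multiplication by the \emph{weight} $\Lambda^{-n}\rho^{k/2}$, is at most $Cn^2H_n$.

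\setcounter{step}{0}
\begin{step}[Second-order terms with $|\nu|=1$]
Let $\kappa':=\kappa-\nu$, and let $\sfM$ be the symmetric matrix with entries $w_{\kappa'+e_i+e_j}$, for $0\leq i,j\leq d$. If $\nu=e_i$ with $i\geq1$, the weighted second-order part of $L^{(\nu)}v_{\kappa'}$ equals $\Lambda\tr((\partial_{x_i}\sfa)\sfM)$. If $\nu=e_0$ and $v:=v_{\kappa'}$, then the second-order part minus $\rho'Yv_z$ is
\[
\rho\alpha_zv_{zz}+(\rho'\beta+2\rho\beta_z)\cdot D_xv_z+\tr(\gamma_zD_x^2v).
\]
After multiplication by the weight, this equals $\Lambda\tr((\partial_\theta\sfa)\sfM)$, because $2\partial_\theta(\sqrt\rho\,\beta)=\rho'\beta+2\rho\beta_z$. In both cases, $\partial\sfa=\sfs\,\partial\sfs+(\partial\sfs)\,\sfs$. The columns of $\sfM$ are the vectors $\bw_{\kappa'+e_j}$, so \eqref{eq:Glaeser} gives
\[
\Lambda|\tr((\partial\sfa)\sfM)|\leq C\Lambda|\sfs\sfM|\leq C\max_jg_{\kappa'+e_j}\leq CH_n .
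\]
\end{step}

\begin{step}[Two exceptional terms]
Let $i\geq1$ and $\mu:=\kappa+e_0-e_i$. The index $\nu=e_i$ produces the term $b^0_{x_i}v_\mu$. By \eqref{eq:Glaeser}, its weighted size is $|b^0_{x_i}|\rho^{-1/2}|w_\mu|\leq C\eta_\mu$. The index $\nu=e_0+e_i$ produces the term $\rho'\alpha_{x_i}v_\mu$, whose weighted size is at most $C\zeta_\mu$. In the first case $\mu_0\geq1$. In the second case $k\geq1$, so $\mu_0\geq2$. Both terms are therefore at most $Ch_\mu\leq CH_n$.
\end{step}

\begin{step}[The remaining terms]
We claim that each remaining term has the form $\psi v_\mu$, where $1\leq|\mu|\leq n$ and one of the following holds:
\begin{enumerate}
\item[(i)] $|\psi|\leq Cn^2\Lambda^{n-|\mu|}\rho^{(\mu_0-k)_+/2}$;
\item[(ii)] $|\psi|\leq Cn^2\Lambda^{n-1-|\mu|}$ and $\mu_0=k+1$.
\end{enumerate}
By \eqref{eq:ViscousBounds}, the weighted size is then at most $Cn^2|w_\mu|$ in case (i) and $Cn^2\eta_\mu$ in case (ii), as required. To verify the claim, we use \eqref{eq:Coefficients} and
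\[
D^\nu(\rho\phi)=\rho D^\nu\phi+\nu_0\rho'D^{\nu-e_0}\phi-\nu_0(\nu_0-1)D^{\nu-2e_0}\phi .
\]

For the first-order terms, $|\mu|=n+1-|\nu|$. Those containing $D^\nu b^i$ with $i\geq1$, or $D^\nu b^0$ with $\nu_0\geq1$, have $\mu_0\leq k$ and obey (i). Those containing $D^\nu b^0$ with $\nu_0=0$ and $|\nu|\geq2$ obey (ii).

For the second-order terms, $|\nu|\geq2$ and $|\mu|=n+2-|\nu|$. Those with $\mu_0\leq k$ obey (i). So do those containing $\rho D^\nu\alpha$ or $\rho D^\nu\beta$, since $\mu_0\leq k+2$. The only other terms contain $\rho'D^{\nu-e_0}\alpha$ with $\nu_0=1$. They obey (ii) if $|\nu|\geq3$, and they were treated in Step 2 if $|\nu|=2$.
\end{step}
This completes the proof.
\end{proof}

Because $|\sfs e_0|=\sqrt\alpha$, we have
\begin{equation}
\label{eq:EasyCross}
|J_\kappa|\leq\zeta_\kappa g_\kappa .
\end{equation}
This suffices in \eqref{eq:Identity} when $k\geq3$. For $k=1$ and $k=2$, we borrow dissipation from the two neighboring normal derivatives.

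\begin{lem}[Cross-term estimate]
\label{lem:Cross}
If $k\geq1$, then $|J_\kappa|\leq Ch_{\kappa-e_0}\left(h_\kappa+h_{\kappa+e_0}\right)$.
\end{lem}

\begin{proof}
By \eqref{eq:Block} and \eqref{eq:ViscousBounds}, for every $\mu$,
\begin{equation}
\label{eq:Structure}
\left|\langle e_0,\sfs\bw_\mu\rangle-\sqrt\alpha\,w_{\mu+e_0}\right|\leq C\sqrt\rho\,g_\mu .
\end{equation}
Set $X:=\Lambda\sqrt\rho$. Taking $\mu=\kappa-e_0$ and multiplying by $\Lambda$, we obtain
\begin{equation}
\label{eq:Zeta}
\Lambda\sqrt\alpha\,|w_\kappa|=X\zeta_\kappa\leq(1+CX)g_{\kappa-e_0}.
\end{equation}
If $X\geq1$, then \eqref{eq:EasyCross} and \eqref{eq:Zeta} give $|J_\kappa|\leq Cg_{\kappa-e_0}g_\kappa$.

Suppose that $X\leq1$. By \eqref{eq:Block}, followed by \eqref{eq:Structure} with $\mu=\kappa$,
\[
|\langle\sfs e_0,\sfs\bw_\kappa\rangle|
\leq\sqrt\alpha\,|\langle e_0,\sfs\bw_\kappa\rangle|+C\Lambda^{-1}\sqrt\rho\,g_\kappa
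\leq\sqrt{\alpha\rho}\left(\zeta_{\kappa+e_0}+Cg_\kappa\right)+C\Lambda^{-1}\sqrt\rho\,g_\kappa .
\]
Hence, by \eqref{eq:Zeta} and \eqref{eq:ViscousBounds},
\[
|J_\kappa|\leq\Lambda\sqrt\alpha\,|w_\kappa|\left(\zeta_{\kappa+e_0}+Cg_\kappa\right)+C|w_\kappa|g_\kappa
\leq Cg_{\kappa-e_0}\left(\zeta_{\kappa+e_0}+g_\kappa\right).
\]
Finally, $\zeta_{\kappa+e_0}\leq h_{\kappa+e_0}$ because $k+1\geq2$.
\end{proof}

\begin{cor}[Differential inequality for one derivative]
\label{cor:OneDerivative}
There is a constant, $C_1=C_1(B,d)$, such that, for all $\kappa=(k,l)$ and $n=|\kappa|$,
\begin{equation}
\label{eq:OneDerivative}
(L-\partial_t)w_\kappa^2\geq\tfrac14h_\kappa^2
-C_11_{\{k=1,2\}}\,h_{\kappa-e_0}\left(h_\kappa+h_{\kappa+e_0}\right)
-C_1^n1_{\{n\geq1\}}\,|w_\kappa|H_n .
\end{equation}
\end{cor}

\begin{proof}
By Lemma \ref{lem:Commutator} and \eqref{eq:ViscousBounds}, the last two terms in \eqref{eq:Identity} are bounded by the last term in \eqref{eq:OneDerivative}. For $k\leq2$, we use Lemma \ref{lem:Cross}. For $k\geq3$, inequality \eqref{eq:EasyCross} gives $2k|J_\kappa|\leq\frac74g_\kappa^2+\frac47k^2\zeta_\kappa^2$, and $k(k-1)-\frac47k^2\geq\frac67$.
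\end{proof}

\subsection{Summation over derivatives of all orders}
The term $h_{\kappa+e_0}$ in \eqref{eq:OneDerivative} leaves an error in every finite sum over $\kappa$. That error involves at most four normal derivatives, so the following qualitative bound will remove it in the limit.

\begin{lem}[Tangential analyticity]
\label{lem:Analytic}
There is a constant, $C'$, depending on $L$, $\Lambda$, and $f$, such that $|\partial_z^kD_x^lu|\leq(C')^{|l|+1}l!$ on $[0,1]\times P$, for all $k\leq4$ and $l\in\NN^d$.
\end{lem}

\begin{proof}
In this proof, constants may depend on $L$, $\Lambda$, and $f$. Let $a_l$ be the $C^{4,2+1/2}_{WF}$ norm of $D_x^lu/l!$, which is finite since $u$ is smooth. We differentiate the equation in $x$ and apply Theorem \ref{thm:EM}. By \eqref{eq:Coefficients} and Bernstein's inequality for $f$,
\[
a_l\leq C\frac{\Lambda^{|l|}}{l!}+C\sum_{0<\nu\leq l}\frac{\Lambda^{|\nu|}}{\nu!}a_{l-\nu}.
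\]
Choose $\eps>0$ such that $C(e^{d\Lambda\eps}-1)\leq\frac12$. Then $\sum_{|l|\leq N}\eps^{|l|}a_l\leq2Ce^{d\Lambda\eps}$ for every $N$.
\end{proof}

We can now give the

\begin{proof}[Proof of Proposition \ref{prop:Frequency}]
We may assume that $|f|_0=1$.

\setcounter{step}{0}
\begin{step}[Choice of weights]
For a constant $K=K(B,d)$ to be chosen, and for $N\geq3$, set
\[
\omega_\kappa:=\exp\left(-K|\kappa|^2+2K(3-k)_+^2\right),\qquad
W:=\sum_{|\kappa|\leq N}\omega_\kappa w_\kappa^2,\qquad
\sD:=\sum_{|\kappa|\leq N}\omega_\kappa h_\kappa^2,
\]
and
\[
R_N:=\sup\sum_{|\mu|=N+1,\ \mu_0\in\{2,3\}}\omega_\mu h_\mu^2,
\]
where the supremum is taken over $0\leq t\leq1$ and the interior of $P$. The function $W$ is smooth on $[0,1]\times P$. For the indices in $R_N$, the factor $\rho^{\mu_0}$ in $w_\mu^2$ cancels the factor $1/\rho$ in $\eta_\mu^2$ and $\zeta_\mu^2$. Lemma \ref{lem:Analytic} thus gives $R_N\leq e^{-KN^2}(C'')^N(N!)^2$, with $C''$ independent of $N$. Hence
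\begin{equation}
\label{eq:Remainder}
R_N\to0\quad\hbox{as }N\to\infty .
\end{equation}
\end{step}

\begin{step}[The function $W$ is almost a subsolution]
If $k=1$ or $k=2$, then
\[
\omega_\kappa\leq e^{-2K}\omega_{\kappa-e_0}\qquad\hbox{and}\qquad
\omega_\kappa^2=e^{-2K}\omega_{\kappa-e_0}\omega_{\kappa+e_0}.
\]
Consequently,
\[
\omega_\kappa h_{\kappa-e_0}\left(h_\kappa+h_{\kappa+e_0}\right)
\leq e^{-K}\left(\omega_{\kappa-e_0}h_{\kappa-e_0}^2+\omega_\kappa h_\kappa^2+\omega_{\kappa+e_0}h_{\kappa+e_0}^2\right).
\]
The sum of these quantities over $|\kappa|\leq N$ with $k=1,2$ is at most $3e^{-K}(\sD+R_N)$.

Next, let $1\leq n=|\kappa|\leq N$. Since $\omega_\mu\geq e^{-K|\mu|^2}$ for all $\mu$, we have
\[
H_n\leq e^{Kn^2/2}\sD^{1/2},\qquad
|w_\kappa|\leq e^{Kn^2/2}W^{1/2},\qquad
|w_\kappa|\leq H_{n-1}\leq e^{K(n-1)^2/2}\sD^{1/2}.
\]
We take the geometric mean of the two bounds for $|w_\kappa|$ and use $\omega_\kappa\leq e^{18K-Kn^2}$ to obtain
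\[
\omega_\kappa|w_\kappa|H_n\leq e^{18K}e^{-Kn/4}W^{1/4}\sD^{3/4}.
\]
There are at most $(d+1)^n$ multi-indices of order $n$. We fix $K$ so large that $3C_1e^{-K}\leq\frac18$ and $(d+1)C_1e^{-K/4}\leq\frac12$. Summing \eqref{eq:OneDerivative} and applying Young's inequality, we find
\[
(L-\partial_t)W\geq\tfrac14\sD-\tfrac18(\sD+R_N)-e^{18K}W^{1/4}\sD^{3/4}\geq-CW-R_N,
\]
where $C$ is independent of $N$ and $\Lambda$. By continuity, the inequality $(L-\partial_t)W\geq-CW-R_N$ also holds on $\partial P$.
\end{step}

\begin{step}[Bounds for the weighted derivatives]
For real $\theta,\theta',\delta$, one has $|\cos(\theta'+i\delta)-\cos\theta|\geq|\sinh\delta\,\sin\theta|$. Hence every point of the complex disk with center $z\in(0,1)$ and radius $\sqrt{\rho(z)}/\Lambda$ corresponds to an angle whose imaginary part is at most $1/\Lambda$ in absolute value. The function $D_x^lf$ is a polynomial in $z$ of degree at most $\Lambda$, and it is bounded by $\Lambda^{|l|}$ on $P$. It is therefore bounded by $e\Lambda^{|l|}$ on this disk. Cauchy's estimate gives $|w_\kappa|\leq e\,k!$ at $t=0$, and so $W(0,\cdot)\leq C$, uniformly in $N$.

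Lemma \ref{lem:MP} now yields $W\leq C(1+R_N)$. Letting $N\to\infty$ and using \eqref{eq:Remainder}, we conclude that
\begin{equation}
\label{eq:Weighted}
\rho^{k/2}|D^\kappa u|\leq C_\kappa\Lambda^{|\kappa|}\quad\hbox{on }[0,1]\times P,
\end{equation}
for all $\kappa$, where $C_\kappa=C(B,d,\kappa)$.
\end{step}

\begin{step}[Passage to the variable $\theta$]
Let $z_0:=\frac12\Lambda^{-2}$. For $z_0\leq z\leq1-z_0$, inequality \eqref{eq:Weighted} gives
\begin{equation}
\label{eq:Unweighted}
|D^\kappa u|\leq C_\kappa\Lambda^{2k+|l|}.
\end{equation}
For $z<z_0$, we expand $D^\kappa u$ about $z_0$ by Taylor's formula of order $k+1$. Each term of the Taylor polynomial obeys \eqref{eq:Unweighted}. By \eqref{eq:Weighted}, the remainder is at most
\[
C_\kappa\int_0^{z_0}s^{k+1}\,s^{-(k+1)}\Lambda^{2k+2+|l|}\,ds\leq C_\kappa\Lambda^{2k+|l|}.
\]
The same argument applies near $z=1$, so \eqref{eq:Unweighted} holds on $P$.

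By the chain rule, $\partial_\theta^j=\sum_{k\leq j}\psi_{j,k}\partial_z^k$, where $|\psi_{j,k}|\leq C_j\rho^{(k-j/2)_+}$. If $2k\leq j$, then \eqref{eq:Unweighted} bounds $|\psi_{j,k}D^\kappa u|$ by a constant times $\Lambda^{j+|l|}$. If $2k>j$, the same bound follows from \eqref{eq:Weighted}, \eqref{eq:Unweighted}, and
\[
\rho^{k-j/2}\min\{\Lambda/\sqrt\rho,\Lambda^2\}^k\leq\rho^{k-j/2}(\Lambda/\sqrt\rho)^{2k-j}\Lambda^{2(j-k)}=\Lambda^j .
\]
\end{step}
This completes the proof.
\end{proof}

\section{Existence and tame estimates for linear operators}
\label{sec:Linear}

\subsection{Admissible operators}
At frequency $\Lambda$, a change of size $\Lambda^{-2}$ in the coefficients acts as a bounded perturbation. This is what allows us to sum the estimates of Section \ref{sec:Frequency}.

\begin{proof}[Proof of Theorem \ref{thm:Linear}]
If $u_t=Lu$, then $(\partial_t-(L-c))u^2\leq2|c|_0u^2$, so uniqueness follows from Lemma \ref{lem:MP}. It suffices to construct the solution for $0\leq t\leq1$. Constants below depend only on $B$, $d$, and $r$.

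\setcounter{step}{0}
\begin{step}[Regularized operators]
By \eqref{eq:Loss}, each coefficient $\phi$ has $C^2$ norm at most $C$ in the variables $(z,x)$. We extend it to a $2\pi$-periodic function of $(z,x)$ with a comparable $C^2$ norm, and apply $S_\Lambda$ \emph{in the variables $(z,x)$}. Then $|\phi-S_\Lambda\phi|\leq C\Lambda^{-2}$. By Bernstein's inequality, $S_\Lambda\phi$ obeys \eqref{eq:Coefficients}, with a constant $C(B,d)$ in place of $B$.

For $\Lambda=2^j$, we form $L_j$ from $L$ by deleting $c$, replacing each other coefficient $\phi$ by $S_\Lambda\phi$, and adding
\[
C_2\Lambda^{-2}\left(\rho\,\partial_z^2+\rho'\partial_z+\Delta_x\right).
\]
For a large enough constant, $C_2=C_2(B,d)$, the operator $L_j$ obeys Hypothesis \ref{hyp:Lambda}, uniformly in $j$. Each coefficient, $\psi$, of $L-c-L_j$ obeys
\begin{equation}
\label{eq:Difference}
|\psi|_0\leq C4^{-j},\qquad|\psi|_{r+1}\leq|L|_{r+1}+C2^{j(r-1)}.
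\end{equation}
\end{step}

\begin{step}[A parametrix]
For $f\in C^\infty(P)$, set $u_j:=e^{tL_j}\Delta_jf$ and $f_j:=|\Delta_jf|_0$. Define
\[
E(t)f:=\sum_{j\geq0}u_j(t),\qquad R(t)f:=\sum_{j\geq0}(L-L_j)u_j(t).
\]
Proposition \ref{prop:Frequency} gives $|u_j|_s\leq C_s2^{js}f_j$ for all $s\in\NN$. Both series therefore converge in $C^\infty(P)$, uniformly in $t$. Moreover, $E(0)f=f$ and $(\partial_t-L)E(t)f=-R(t)f$.

We combine \eqref{eq:Loss} and \eqref{eq:Difference} with the product inequality $|vv'|_s\leq C(|v|_0|v'|_s+|v|_s|v'|_0)$ to obtain
\[
|(L-L_j)u_j|_0\leq Cf_j,\qquad
|(L-L_j)u_j|_{r+1}\leq C\left(2^{j(r+1)}+4^j|L|_{r+1}\right)f_j .
\]
Hence, for all $i\geq0$,
\begin{align*}
|\Delta_iR(t)f|_0&\leq C\sum_{j\geq i}f_j+C2^{-i(r+1)}\sum_{j<i}\left(2^{j(r+1)}+4^j|L|_{r+1}\right)f_j\\
&\leq C2^{-ir}\left(\|f\|_r+|L|_{r+1}\|f\|_3\right).
\end{align*}
In the same way, $\|E(t)f\|_r\leq C\|f\|_r$. Taking $r=3$ and recalling that $|L|_4\leq B$, we also have $\|R(t)f\|_3\leq C\|f\|_3$. Thus, with $N_r(f):=\|f\|_r+|L|_{r+1}\|f\|_3$,
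\begin{equation}
\label{eq:Parametrix}
N_r(E(t)f)+N_r(R(t)f)\leq CN_r(f),\quad0\leq t\leq1.
\end{equation}
\end{step}

\begin{step}[Removal of the error]
Let $\psi_0(t):=R(t)f$ and $\psi_{n+1}(t):=\int_0^tR(t-\tau)\psi_n(\tau)\,d\tau$. By \eqref{eq:Parametrix}, we have $N_r(\psi_n(t))\leq C^{n+1}t^nN_r(f)/n!$ for every $r\geq3$. So $\psi:=\sum_n\psi_n$ belongs to $C([0,1];C^\infty(P))$ and obeys
\[
\psi(t)=R(t)f+\int_0^tR(t-\tau)\psi(\tau)\,d\tau .
\]
It follows that
\[
u(t):=E(t)f+\int_0^tE(t-\tau)\psi(\tau)\,d\tau
\]
solves $u_t=Lu$ with $u(0)=f$, and $N_r(u(t))\leq CN_r(f)$. The equation shows that $u$ is also smooth in $t$.
\end{step}
This proves \eqref{eq:Tame} and the theorem.
\end{proof}

\subsection{Arbitrary degeneracy factors}

\begin{proof}[Proof of Theorem \ref{thm:Theta}]
After rescaling $\vartheta$, $a$, and $g_0$, we may assume that $|\vartheta|\leq\frac14$. Fix a smooth function $\chi=\chi(z)\geq0$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[\frac34,1]$. On $P$, set $X_i:=\partial_{x_i}+\vartheta_{x_i}\partial_z$ and
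\[
L:=\chi(z)\left(z\sum_{i,j=1}^da^{ij}X_iX_j+b\cdot D_x+(g_0+g_1z)\partial_z\right)-c .
\]
This operator has the form \eqref{eq:L}, with $\beta=\chi aD\vartheta/(1-z)$, $\alpha=\beta\cdot D\vartheta$, and $\gamma=\chi za$. Its principal symbol is non-negative, and $b^0=g_0\geq0$ at $z=0$, so it is admissible. If $U\in C^2(P)$ and $u(x):=U(\vartheta(x),x)$, then the chain rule and \eqref{eq:Inward} give
\[
(LU)(\vartheta(x),x)=-Au(x),\quad x\in\sO.
\]
A function in $C^k(P)$ extends to $[-1,1]\times\TT^d$, also when $k=\infty$ \cite{Seeley}. Hence $U\mapsto u$ maps $C^k(P)$ continuously to $C^k(\bar\sO)$.

We regard $f$ as a function on $P$ which is independent of $z$. Then $U=e^{tL}f$ yields the solution to the parabolic problem. Iterating \eqref{eq:Tame} with $r=2k+1$ and using \eqref{eq:Loss}, we find a constant, $\mu_k>\sup|c|$, such that
\[
\|e^{tL}f\|_{C^k(P)}\leq C\|e^{tL}f\|_{2k+1}\leq Ce^{(\mu_k-1)t}\|f\|_{C^{2k+1}(\TT^d)}.
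\]
For $\mu\geq\mu_k$, the function $U=\int_0^\infty e^{-\mu t}e^{tL}f\,dt$ solves $(\mu-L)U=f$. It yields the solution to the elliptic problem, with the stated estimate.

For uniqueness, note that $\dot\vartheta\geq g_1\vartheta$ along the flow of $b$ in $\sO$. The forward flow therefore preserves $\sO$, and hence $\bar\sO$. If $v\in C^2(\bar\sO)$ attains its maximum over $\bar\sO$ on $\partial\sO$, then $\vartheta=0$ and $b\cdot Dv\leq0$ at that point. Thus $Av\geq cv$ at every maximum point. The usual maximum principle argument now gives uniqueness for both problems.
\end{proof}

\section{Existence of smooth solutions to the free boundary problem}
\label{sec:Nonlinear}
We shall use the Nash--Moser theorem in the following form \cite[Theorems II.3.1.1 and III.1.1.1]{HamiltonNM}.

\begin{thm}[Nash--Moser inverse function theorem]
\label{thm:NM}
Let $\sX$ be a tame Fr\'echet space, let $\sU\subset\sX$ be open, and let $\sP:\sU\to\sX$ be a smooth tame map. Suppose that $D\sP(v)$ is invertible for each $v\in\sU$, and that $(v,f)\mapsto D\sP(v)^{-1}f$ is continuous and tame. Then $\sP$ is locally invertible. In particular, its image is open.
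\end{thm}

\subsection{The hodograph equation}
Hypothesis \ref{hyp:F} is preserved when $p$ is multiplied by a positive constant, so we may assume that $|p_0|\leq\frac14$. For a function $\sigma$ on $P$ with $\sigma_z>0$, define
\[
q:=-\frac{D_x\sigma}{\sigma_z},\qquad
E:\RR^d\to\RR^{1+d},\quad E\xi:=(q\cdot\xi,\xi),\qquad
M:=-\frac{E^T(D^2\sigma)E}{\sigma_z}.
\]
If a level set of $\sigma$ is the graph $z=p(x)$, then $q=Dp$ and $M=D^2p$ on that graph. With $\chi$ as in the proof of Theorem \ref{thm:Theta}, we consider
\begin{equation}
\label{eq:Hodograph}
\sigma_t=\sG(\sigma):=-\chi(z)\,\sigma_zF(x,z,q,M),\qquad\sigma(0,z,x)=\sigma_0:=z-p_0(x).
\end{equation}
Note that $\partial_z\sigma_0=1$, whether or not $Dp_0$ vanishes.

\begin{lem}[Admissibility of the linearized operator]
\label{lem:Linearization}
Assume Hypothesis \ref{hyp:F}. If $\sigma\in C^\infty(P)$ and $\sigma_z>0$, then $L_\sigma:=D\sG(\sigma)$ is admissible, with $c=0$. Its coefficients are smooth functions of $(z,x,D\sigma,D^2\sigma)$ on the set where $\sigma_z>0$.
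\end{lem}

\begin{proof}
Let $\xi:=E^TD\sigma_z$. The variations of $q$ and $M$ in the direction $u$ are
\[
\dot q=-\frac{D_xu+qu_z}{\sigma_z},\qquad
\dot M=-\frac{u_zM+E^T(D^2u)E+\dot q\otimes\xi+\xi\otimes\dot q}{\sigma_z}.
\]
Therefore,
\begin{align*}
L_\sigma u&=\chi\tr\left(EF_ME^TD^2u\right)+\chi\left(\tr(F_MM)-F\right)u_z\\
&\quad+\chi\left(F_q-2\sigma_z^{-1}F_M\xi\right)\cdot(D_xu+qu_z).
\end{align*}
The principal symbol is non-negative by \eqref{eq:H1}. By \eqref{eq:H2}, we have $F_Mq=zG(x,z,q,M)$ for a smooth vector-valued function $G$. So $L_\sigma$ has the form \eqref{eq:L}, with $\beta=\chi G/(1-z)$, $\alpha=q\cdot\beta$, and $\gamma=\chi F_M$. At $z=0$, conditions \eqref{eq:H2} and \eqref{eq:H3} give
\[
b^0=\tr(F_MM)-F+q\cdot F_q\geq0 .
\]
Near $z=1$, all coefficients vanish.
\end{proof}

\begin{prop}[Local solvability of the hodograph equation]
\label{prop:Hodograph}
For some $T>0$, equation \eqref{eq:Hodograph} has a solution $\sigma\in C^\infty([0,T]\times P)$.
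\end{prop}

\begin{proof}
We regard $t$ as one more variable on the torus $\TT$, and we include $t$-derivatives in the norms $|\cdot|_r$ and $\|\cdot\|_r$.

\setcounter{step}{0}
\begin{step}[The nonlinear map]
Equation \eqref{eq:Hodograph} determines the formal Taylor series of $\sigma$ at $t=0$. By Borel's theorem, there is $\tilde\sigma\in C^\infty(\TT\times P)$ such that $\tilde\sigma(0,\cdot)=\sigma_0$ and $\tilde\sigma_t-\sG(\tilde\sigma)$ vanishes to infinite order at $t=0$. After multiplying $\tilde\sigma-\sigma_0$ by a cutoff function of $t$, we have $\tilde\sigma_z\geq\frac34$.

Let $\sX$ be the space of functions in $C^\infty([0,1]\times P)$ which vanish to infinite order at $t=0$, graded by the norms $|\cdot|_r$. Extension by zero embeds $\sX$ in the tame space $C^\infty([-1,1]\times\TT^{1+d})$. We obtain a tame projection onto $\sX$ by subtracting the Seeley extension \cite{Seeley} of the restriction to $t\leq0$, and then taking the even part in $\theta$. So $\sX$ is tame \cite[\S II.1.3]{HamiltonNM}.

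Seeley's theorem also provides a linear extension, $v\mapsto\bar v\in C^\infty(\TT\times P)$, for $v\in\sX$, such that $\bar v=0$ for $-2\leq t\leq0$ and $|\bar v|_r\leq C_r|v|_r$. Let $\sU:=\{v\in\sX:|v|_8<\eps\}$, where $\eps$ is so small that $\sigma:=\tilde\sigma+\bar v$ obeys $\sigma_z\geq\frac12$. Define
\[
\sP:\sU\to\sX,\qquad\sP(v):=\left(\sigma_t-\sG(\sigma)\right)\big|_{0\leq t\leq1}.
\]
By \eqref{eq:Loss}, the operator $\partial_z$ is tame. Composition with a smooth function is a smooth tame map \cite[\S II.2.2]{HamiltonNM}, and hence so is $\sP$.
\end{step}

\begin{step}[Inverse of the derivative]
We have $D\sP(v)=\partial_t-L_\sigma$, which is injective on $\sX$ by Lemmas \ref{lem:MP} and \ref{lem:Linearization}. The operator $\hat L:=L_\sigma-\partial_t$ is admissible on $[0,1]\times\TT^{d+1}$, with tangential variables $(x,t)$. By \eqref{eq:Loss} and the tame estimate for compositions,
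\[
|\hat L|_r\leq C_r(1+|v|_{r+4}).
\]
In particular, $|\hat L|_4$ is bounded on $\sU$. For $f\in\sX$, Theorem \ref{thm:Linear} allows us to define
\[
u:=\int_0^1e^{\tau\hat L}\bar f\,d\tau .
\]
For fixed $t_0$, the function $\tau\mapsto(e^{\tau\hat L}\bar f)(t_0+\tau,\cdot)$ solves $w_\tau=L_{\sigma(t_0+\tau)}w$ with initial value $\bar f(t_0,\cdot)$. By Lemma \ref{lem:MP}, it follows that $(e^{\tau\hat L}\bar f)(t,\cdot)=0$ whenever $-2\leq t-\tau\leq0$. Hence $u=0$ for $-1\leq t\leq0$, and
\[
(\partial_t-L_\sigma)u=-\hat Lu=\bar f-e^{\hat L}\bar f=f\quad\hbox{for }0\leq t\leq1 .
\]
Thus $D\sP(v)$ is invertible, and $V(v)f:=D\sP(v)^{-1}f$ is the restriction of $u$. By \eqref{eq:Tame}, for $r\geq2$,
\[
|V(v)f|_r\leq C_r\|u\|_{r+1}\leq C_r\left(|f|_{r+1}+|v|_{r+6}|f|_3\right).
\]
This is a tame estimate. Together with the identity
\[
V(v)f-V(v')f=V(v)(L_\sigma-L_{\sigma'})V(v')f,
\]
it also shows that $(v,f)\mapsto V(v)f$ is continuous.
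\end{step}

\begin{step}[Conclusion]
By Theorem \ref{thm:NM}, the image of $\sP$ contains a neighborhood of $g:=\sP(0)$. Extend $g$ by zero to $t<0$. The translates $g(\cdot-T)$ converge to $g$ in $\sX$ as $T\downarrow0$. So, for small $T>0$, there is $v\in\sU$ with $\sP(v)=g(\cdot-T)$. This function vanishes for $0\leq t\leq T$, and hence $\sigma=\tilde\sigma+v$ solves \eqref{eq:Hodograph} there.
\end{step}
This completes the proof.
\end{proof}

\subsection{Return to the original variables}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Let $\sigma$ be given by Proposition \ref{prop:Hodograph}. We extend $\sigma-\sigma_0$ smoothly to $-1\leq z\leq1$ by Seeley's operator in the variable $z$. The extension vanishes at $t=0$. After decreasing $T$, we therefore have $\sigma_z\geq\frac12$ and $|\sigma-\sigma_0|<\frac14$. The equation
\[
\sigma(t,p(t,x),x)=0
\]
then defines a smooth function $p:[0,T]\times\TT^d\to(-\frac12,\frac12)$, with $p(0,\cdot)=p_0$. Wherever $p\geq0$, equation \eqref{eq:Hodograph} gives $p_t=-\sigma_t/\sigma_z=F(x,p,Dp,D^2p)$. This proves existence. Item \eqref{item:Unique} follows from Proposition \ref{prop:Comparison}.

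Differentiating \eqref{eq:H2} with respect to $q$ at $q=0$ shows that $F_M(x,0,0,M)=0$. Therefore,
\begin{equation}
\label{eq:Zero}
F(x,0,0,M)=0,\quad\forall\,x\in\TT^d,\ M\in\sS(d).
\end{equation}
Hence $F(x,p,Dp,D^2p)=gp-V\cdot Dp$, for a smooth function $g$ and a smooth vector field $V$ on $[0,T]\times\TT^d$. Along the flow, $\Phi_t$, of $V$, we have $\dot p=gp$ as long as $p>0$. A trajectory can therefore neither enter nor leave $\{p>0\}$, which proves Item \eqref{item:Flow}.

For Item \eqref{item:Parameters}, we regard the parameter as an additional space variable whose derivatives do not appear in the equation. Hypothesis \ref{hyp:F} holds on $\TT^{d+k}$, and we apply the existence statement there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PME}]
Without changing $(p_0)_+$, we may assume that $p_0=-1$ outside a ball. We cut off $a$ and $b$ outside a larger ball and regard the data as defined on a large torus. Consider
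\[
p_t=(m-1)p\Div(aDp-b)+(aDp-b)\cdot Dp .
\]
Here $F_M=(m-1)za$, and $q\cdot F_q-F=\langle aq,q\rangle\geq0$ at $z=0$. So Hypothesis \ref{hyp:F} holds, and Theorem \ref{thm:Main} provides a smooth solution. For small $T$, it is negative outside the first ball, and we may transfer it back to $\RR^d$.

The function $u^m$ is $C^1$, with $Du^m=uDp$. On $\{p>0\}$, the equation for $p$ is equivalent to $u_t+\Div(uV)=0$, where $V:=b-aDp$ is smooth. As above, the flow of $V$ preserves $\{p>0\}$ and its complement. Hence $u(t,\cdot)\,dx$ is the image of $u(0,\cdot)\,dx$ under that flow, which gives \eqref{eq:GeneralPME} in the sense of distributions. The free boundary is the image of $\partial\{p_0>0\}$ under the same flow, and this proves the final assertion.
\end{proof}

\appendix

\section{Comparison principle for smooth solutions}
\label{sec:Comparison}
The following result requires no regularity of either free boundary.

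\begin{prop}[Comparison principle]
\label{prop:Comparison}
Assume Hypothesis \ref{hyp:F}. Suppose that $p,\psi\in C^\infty([0,T]\times\TT^d)$ obey the differential equation in \eqref{eq:FBP}, each on its own positivity set. If $p_+\leq\psi_+$ at $t=0$, then $p_+\leq\psi_+$ on $[0,T]\times\TT^d$.
\end{prop}

\begin{proof}
Write $F[v]:=F(x,v,Dv,D^2v)$. Let $\phi:=p-\eps e^{Kt}$ and $Z:=\{\phi\geq0\}$, a compact subset of $\{p>0\}$. Since $F$ is locally Lipschitz in $z$, we can fix $K$ such that, for all small $\eps>0$,
\begin{equation}
\label{eq:Strict}
\phi_t<F[\phi]\quad\hbox{on }Z.
\end{equation}
It suffices to prove that $\psi>\phi$ on $Z$. This holds at $t=0$.

At a point where $\phi=0$ and $D\phi=0$, we have $\phi_t<0$ by \eqref{eq:Strict} and \eqref{eq:Zero}. It follows that every point of $Z$ with $t>0$ is a limit of points of $Z$ at earlier times.

Suppose that $t_0>0$ is the first time at which $\psi\leq\phi$ at some point $(t_0,x_0)\in Z$. By the preceding paragraph, $\psi\geq\phi$ on $Z\cap\{t\leq t_0\}$, with equality at $(t_0,x_0)$. Moreover, this point lies in the closure of $\{\psi>0\}$, so $\psi_t=F[\psi]$ there. We consider three cases at $(t_0,x_0)$.

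If $\phi>0$, then $D\psi=D\phi$, $D^2\psi\geq D^2\phi$, and $\psi_t\leq\phi_t$. By \eqref{eq:Strict} and \eqref{eq:H1}, we obtain $\psi_t<F[\phi]\leq F[\psi]$.

If $\phi=0$ and $q:=D\phi\neq0$, then $\psi-\phi$ has a minimum on $\{\phi(t_0,\cdot)\geq0\}$ at $x_0$. The Lagrange conditions give $D\psi=\lambda q$, with $\lambda\geq1$, and $D^2\psi\geq\lambda D^2\phi$ on $q^\perp$. Following the hypersurface $\{\phi=0\}$ backward in time gives $\psi_t\leq\lambda\phi_t$. By \eqref{eq:Strict} and \eqref{eq:Monotone}, we obtain $\psi_t<\lambda F[\phi]\leq F[\psi]$.

If $\phi=0$ and $D\phi=0$, then $\phi_t<0$. So $Z$ contains $(t_0-s,x_0+s\xi)$, for each $\xi\in\RR^d$ and all small $s>0$. Hence $D\psi=0$ and $\psi_t\leq\phi_t<0=F[\psi]$, by \eqref{eq:Zero}.

Each case contradicts $\psi_t=F[\psi]$.
\end{proof}

\end{document}
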